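\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}

\title{Symplectically equivalent singularities in different $\mu$-constant classes}
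\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two isolated hypersurface singularities are $\mu$-constant equivalent if they are joined by a family with constant Milnor number. We show that symplectic topology does not detect this relation. For every $n \geq 3$ there are arbitrarily many germs on $\bC^n$, pairwise inequivalent even up to Galois conjugation, whose links are contact isotopic in $S^{2n-1}$ and whose Milnor fibrations are Liouville deformation equivalent. In particular, the embedded topological type of a surface singularity in $\bC^3$ does not determine it up to $\mu$-constant deformation and complex conjugation. The proof rests on (i) a control of the tangent cone along $\mu$-constant families of superisolated singularities (Proposition~\ref{prop;stable}) and (ii) line arrangements which become isotopic once a single line is allowed to bend slightly (Lemma~\ref{lem;bent}).
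\end{abstract}

\maketitle

\section{Introduction}

Two germs $f, g \colon (\bC^n, 0) \to (\bC, 0)$ with isolated critical points are \emph{$\mu$-constant equivalent} if they are the ends of a continuous family of germs with constant Milnor number $\mu$. For $n \neq 3$, such germs have the same embedded topological type by the theorem of L\^e--Ramanujam \cite{LR76}.

For plane curves the converse is classical, since the topological type is encoded in the Puiseux expansions. For $n \geq 4$ the topological type is a coarse invariant. It is determined by the Seifert form, and topologically distinct plane curves can have the same Seifert form \cite{DBM94}, and hence topologically equivalent suspensions. For $n = 3$, Zariski pairs of plane curves give singularities with the same abstract link which differ in their embedded topology \cite{Artal91}, or which lie in different components of the $\mu^\ast$-constant stratum \cite{EO24}.

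A singularity carries much finer data than its topology. Its link is a contact submanifold of the sphere \cite{Var80}, and its Milnor fiber is a Liouville domain (see \cite{Kea15}). These structures remember algebraic information. For example, the embedded contact link determines the multiplicity and the log canonical threshold \cite{McL19}, and the symplectic monodromy underlies the proof that $\mu$-constant families are equimultiple \cite{FBP24}. It is therefore natural to ask whether they determine the singularity up to $\mu$-constant equivalence.

We prove in Theorem~\ref{thm;main} that the answer is negative for every $n \geq 3$. For each $k$ we construct polynomials $f_1, \dots, f_k$ in three variables such that the germs
\[
    f_j^{[n]} \coloneqq f_j(x, y, z) + w_1^2 + \dots + w_{n-3}^2
\]
have contact isotopic links in $S^{2n-1}$, and their Milnor fibrations are deformation equivalent as bundles of Liouville domains. Nevertheless $f_j^{[n]}$ is not $\mu$-constant equivalent to $f_i^{[n]}$, or to any of its Galois conjugates, when $i \neq j$.

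The $f_j$ are superisolated in the sense of Luengo \cite{Lue87}: one blow-up turns the zero fiber into two smooth components, which meet along the projectivized tangent cone. We take this curve to be a line arrangement made of two halves with parameters $t$ and $t'$, tied together by one line which imposes $t^N = t'^N$. We first show that the root of unity $t/t'$ cannot change in a $\mu$-constant family (see Theorem~\ref{thm;field}). We then bend the tying line. This frees the argument of $t$, at the cost of an arbitrarily small failure of the Cauchy--Riemann equations (Proposition~\ref{prop;uniform}), and the contact and symplectic structures tolerate such a failure.

As a consequence, there are arbitrarily many surface singularities in $\bC^3$ with the same oriented embedded topological type which are pairwise not $\mu$-constant equivalent, even up to complex conjugation (Corollary~\ref{cor;surface}). To our knowledge this is also new. Related constructions are discussed in Remark~\ref{rmk;related}.

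\section{Superisolated Singularities}

\subsection{Line Arrangements}

An \emph{arrangement} is a finite labelled set of distinct lines in $\bP^2$. A \emph{multiple point} is a point on at least two of them. Two arrangements have the \emph{same incidences} if the same triples of labels give concurrent lines.

We use homogeneous coordinates $[x:y:z]$, and affine coordinates $(x, y)$ on the chart $z = 1$. A line is \emph{vertical} if it passes through $O = [0:1:0]$. The following example is an instance of von Staudt's construction of products by incidences.

\begin{example}\label{ex;arr}
Fix $N \geq 2$ and consider the triangle
\[
    L = \{y = 0\}, \qquad M_0 = \{x - y = 0\}, \qquad M_\infty = \{z - y = 0\}.
\]
The lines which miss its vertices are
\[
    \ell(a, c) = \{x - az - (1 - a - c) y = 0\}, \qquad (a, c) \in (\bC^\ast)^2.
\]
The line $\ell(a, c)$ meets $L$ at $x = a$, meets $M_\infty$ at $x = 1 - c$, and meets $M_0$ at $y/(1 - y) = a/c$. Hence two such lines meet on $L$, $M_\infty$ or $M_0$ exactly when they have the same value of $a$, $c$ or $a/c$ respectively.

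Let $\cA(t)$ consist of $L$, $M_0$, $M_\infty$ and the lines
\[
    \ell(t^i, 3) \ \ (0 \leq i \leq N), \qquad \ell(t^i, 3t) \ \ (1 \leq i \leq N), \qquad \ell(-1, 3), \qquad \ell(\pm 1, -3).
\]
Let $\cV(t)$ consist of the four vertical lines
\[
    x = z, \qquad x = -z, \qquad z = 0, \qquad x = t^N z.
\]
The equations still make sense at $t = 0$. No line of $\cA(0)$ is vertical, and these lines meet $x = 0$ at $y \in \{0, \pm 1, \pm \frac13, \frac15\}$. Concurrency of three lines is a polynomial condition on $t$. We may thus choose $0 < \tau_0 < 1$ such that, for $0 < |t| \leq \tau_0$, the $2N + 7$ lines of $\cA(t)$ are distinct and not vertical, and the incidences of $\cA(t) \cup \cV(t)$ do not depend on $t$.

For $b = (b_1, b_2) \in \bC^2$, the map $T_b [x:y:z] = [x : y + b_1 x + b_2 z : z]$ preserves every vertical line. Suppose that $0 < |t|, |t'| \leq \tau_0$, that $t^N = t'^N$, and that $\cA(t)$ and $T_b \cA(t')$ have no common line. Then $\cV(t) = \cV(t')$, and
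\begin{align}\label{eqn;arr}
    \cC(t, t', b) = \cA(t) \cup T_b \cA(t') \cup \cV(t)
\end{align}
is an arrangement of $4N + 18$ lines.
\end{example}

\begin{lemma}\label{lem;root}
Suppose that $\cC(t, t', b)$ is joined, through a path of arrangements with the same incidences, to an arrangement whose lines are all defined over a subfield $\bK \subseteq \bC$. Then $t/t' \in \bK$.
\end{lemma}

\begin{proof}
Take any arrangement on the path, and call its lines by their labels in \eqref{eqn;arr}. Choose coordinates in which $L$, $M_0$, $M_\infty$ and $\ell(1, 3)$ have the equations above. The line labelled $\ell(t, 3)$ then has parameters $(u, 3)$ for some $u \in \bC^\ast$. This $u$ is a cross-ratio of four multiple points on $L$.

The line labelled $\ell(t, 3t)$ has $a = u$ and $a/c = 1/3$, so $c = 3u$. Therefore all the lines labelled $\ell(t^i, 3t)$ have $c = 3u$. If $\ell(t^i, 3)$ has parameters $(u^i, 3)$, then $\ell(t^{i+1}, 3t)$ has $a/c = u^i/3$ and so $a = u^{i+1}$. It follows that $\ell(t^{i+1}, 3)$ has parameters $(u^{i+1}, 3)$.

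Similarly, the lines labelled $\ell(-1, 3)$, $\ell(-1, -3)$ and $\ell(1, -3)$ have parameters $(a, 3)$, $(a, 3a)$ and $(1, 3a)$ for some $a \neq 1$. The first and the third meet on $M_0$, so $a^2 = 1$ and $a = -1$.

The four concurrent lines labelled by $\cV(t)$ thus cut $L$ at $1, -1, \infty, u^N$. In the same way they cut the line labelled $T_b L$ at $1, -1, \infty, u'^N$ in a suitable coordinate, where $u'$ is the corresponding cross-ratio. Projection from their common point preserves cross-ratios, so $u^N = u'^N$. Hence $u/u'$ is a root of unity which varies continuously along the path, and it is constantly equal to $t/t'$. At the end of the path we have $u, u' \in \bK$.
\end{proof}

\subsection{Deformations: \texorpdfstring{$\mu$}{mu}-Constant Families}

A \emph{$\mu$-constant family} is a family of power series $f_s$, $s \in [0, 1]$, without constant term, whose coefficients are continuous in $s$ and whose Milnor number at the origin is finite and independent of $s$. We rely on the following theorem of Fern\'andez de Bobadilla and Pe{\l}ka.

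\begin{theorem}[{\cite[Theorem 1.1]{FBP24}}]\label{thm;FBP}
In any number of variables, the multiplicity is constant in a $\mu$-constant family.
\end{theorem}

Write a series in three variables as $f = F + G + \cdots$, where $F \neq 0$ and $G$ are homogeneous of degrees $m \geq 2$ and $m + 1$. We call $C = \{F = 0\} \subseteq \bP^2$ the \emph{tangent cone} of $f$. The series $f$ is \emph{superisolated} if $\nabla F$ and $G$ have no common zero in $\bP^2$. This is an open condition on $(F, G)$, and it implies that $F$ is reduced.

The next proposition is a form of the Milnor number formulas in \cite{Lue87, MH00}. We include a proof, since the case of a nonreduced $F$ is essential for us.

\begin{proposition}\label{prop;mu}
Suppose that $\mu(f)$ is finite, and let $e$ be the degree of the reduced curve $C$. Then
\begin{align}\label{eqn;mu}
    \mu(f) \geq \mu_0(C) \coloneqq m^3 - 3 + \chi(C) - (m + 1)(m + e - 2).
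\end{align}
If $F$ is reduced, equality holds if and only if $f$ is superisolated.
\end{proposition}

\begin{proof}
By finite determinacy we may assume that $f$ is a polynomial. Call $G$ \emph{transverse} if it defines a smooth curve $\Gamma$ which meets $C$ transversally at smooth points of $C$. Transverse forms are Zariski open and dense.

We claim that if $f$ is superisolated or $G$ is transverse, then
\begin{align}\label{eqn;grad}
    |\nabla (F + G)(p)| \geq c\,|p|^m
\end{align}
for some $c > 0$ and all small $p$. Otherwise there are numbers $u_\nu \to 0^+$ and unit vectors $q_\nu \to q$ with
\[
    u_\nu^{-1} \nabla F(q_\nu) + \nabla G(q_\nu) \longrightarrow 0.
\]
Then $\nabla F(q_\nu) = O(u_\nu)$ and $\nabla F(q) = 0$. The {\L}ojasiewicz gradient inequality gives $F(q_\nu) = o(u_\nu)$, and Euler's identity now gives $G(q) = 0$. This is impossible if $f$ is superisolated. If $G$ is transverse, then near $q$ the form $F$ is a unit times a power of a function $R$ with $R(q) = 0$ and $\nabla R(q) \neq 0$. Hence $\nabla G(q)$ is a multiple of $\nabla R(q)$, which contradicts transversality. This proves the claim.

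The Milnor number is the degree of $\nabla f/|\nabla f|$ on a small sphere. In the two cases above, \eqref{eqn;grad} therefore shows that $\mu(f) = \mu(F + G)$, and that this number is locally constant in $G$.

Now let $G$ be transverse. By B\'ezout's theorem, $F + G$ has $m^3$ critical points in $\bC^3$, counted with multiplicity. At a critical point $p \neq 0$ we have $mF + (m+1)G = 0$, so transversality forces $[p] \in U = \bP^2 \setminus (C \cup \Gamma)$. On the line over a point of $U$, the function $F + G$ has a unique nonzero critical point. It is nondegenerate, and the critical value is a fixed nonzero multiple of $F^{m+1}/G^m$. Thus the nonzero critical points of $F + G$ correspond, with multiplicities, to the zeros of $d \log (F^{m+1}/G^m)$ on $U$.

On a log resolution of $C \cup \Gamma$, obtained by blowing up over the singular points of $C$, this form has a nonzero residue along every boundary component. So it has no zero on the boundary as a section of the logarithmic cotangent bundle. The number of its zeros is therefore the second Chern number of that bundle, namely
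\[
    \chi(U) = 3 - \chi(C) - (m + 1)(2 - m) + e(m + 1).
\]
Hence $\mu(f) = m^3 - \chi(U) = \mu_0(C)$. Upper semicontinuity of $\mu$ gives \eqref{eqn;mu} for arbitrary $G$. For a reduced $F$, the forms $G$ which make $f$ superisolated form a connected open set, so equality holds for all of them.

Finally, suppose that $F$ is reduced and that $G$ vanishes at a singular point of $C$, say $[0:0:1]$. Write $f(za, zb, z) = z^m v(a, b, z)$. Then $v$ and $dv$ vanish at the origin. The germ $\{v_a = v_b = 0\}$ meets $z = 0$ only at the origin, so it contains a curve branch on which $z \not\equiv 0$. Along this branch $dv = v_z\, dz$, and hence $v/z \to 0$. A point of the branch with $z \neq 0$ gives a critical point of $f + s z^{m+1}$ exactly when
\[
    s = - \frac{m v + z v_z}{(m + 1) z}.
\]
The right side tends to $0$. It is not identically zero, because $\mu(f)$ is finite. So for small $s \neq 0$ a critical point splits off from the origin, and $\mu(f) > \mu(f + s z^{m+1}) \geq \mu_0(C)$.
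\end{proof}

\begin{proposition}\label{prop;stable}
Let $f_s$ be a $\mu$-constant family in three variables. If one member is superisolated and its tangent cone is a union of lines, then the same holds for every member. Moreover, the tangent cones form a path of arrangements with the same incidences.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm;FBP} all members have the same multiplicity $m$, so their initial forms vary continuously. Let $C_s$ be the tangent cone of $f_s$. Let $I$ be the set of $s$ for which $f_s$ is superisolated and $C_s$ is a union of lines.

We first show that $I$ is open. Let $s_0 \in I$. For $s$ near $s_0$ the series $f_s$ is superisolated, so $\chi(C_s) = \chi(C_{s_0})$ by Proposition~\ref{prop;mu}. The Milnor numbers of a reduced plane curve $C$ of degree $m$ add up to $\chi(C) - m(3 - m)$. By semicontinuity, the Milnor numbers of $C_s$ near each multiple point $q$ of $C_{s_0}$ must then add up to $\mu(C_{s_0}, q)$.

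The non-splitting theorem \cite{Gab74, Laz73, Le73} says that in this situation $C_s$ has only one singular point near $q$. It moves continuously, and by Theorem~\ref{thm;FBP} it keeps the multiplicity $l_q$ of $q$. The total $\delta$-invariant of $C_s$ is thus at least $\sum_q \binom{l_q}{2} = \binom{m}{2}$. By the genus formula it is at most $\binom{m-1}{2} + r - 1$, where $r$ is the number of components of $C_s$. So $r = m$ and $C_s$ is a union of lines. These lines are close to those of $C_{s_0}$, and they have the same incidences because the multiplicities $l_q$ are preserved.

It remains to show that $I$ is closed. For distinct lines $\ell_1, \dots, \ell_e$ with union $C$, put
\[
    b(C) = \sum_{i} \# \Big( \ell_i \cap \bigcup_{j < i} \ell_j \Big) = 2e - \chi(C).
\]
By \eqref{eqn;mu}, the sum $\mu_0(C) + (m - 1)e + b(C)$ depends only on $m$.

Let $s_\nu \to s$ with $s_\nu \in I$. After passing to a subsequence, the $m$ lines of $C_{s_\nu}$ converge, and $C_s$ is a union of $e \leq m$ lines. Order the lines so that the first $e$ have distinct limits. The first $e$ terms of the sum defining $b$ cannot increase in the limit, so $b(C_s) \leq b(C_{s_\nu})$ for large $\nu$. Therefore
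\[
    \mu(f_s) \geq \mu_0(C_s) \geq \mu_0(C_{s_\nu}) + (m - 1)(m - e) = \mu(f_s) + (m - 1)(m - e).
\]
It follows that $e = m$ and $\mu(f_s) = \mu_0(C_s)$. Proposition~\ref{prop;mu} gives $s \in I$.
\end{proof}

For a series $f(x, y, z)$ and $n \geq 3$, we write $f^{[n]} = f + w_1^2 + \dots + w_{n-3}^2$.

\begin{theorem}\label{thm;field}
Let $f$ be superisolated with tangent cone $\cC(t, t', b)$. Let $f'$ have multiplicity at least $3$, and suppose that its tangent cone is a union of lines, each defined over $\bK \subseteq \bC$. If $f^{[n]}$ and $f'^{[n]}$ are $\mu$-constant equivalent for some $n \geq 3$, then $t/t' \in \bK$.
\end{theorem}

\begin{proof}
By the splitting lemma \cite[Theorem I.2.47]{GLS07}, a germ with an isolated critical point is right equivalent to the sum of a nondegenerate quadratic form and a \emph{residual part} of multiplicity at least $3$ in the remaining variables. The residual part is unique up to right equivalence, and the number of its variables is the corank.

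Let $g_s$ be a $\mu$-constant family from $f^{[n]}$ to $f'^{[n]}$, and fix $s_0$. Choose linear coordinates $(v, w)$ in which the quadratic part of $g_{s_0}$ is a nondegenerate form in $w$. For $s$ near $s_0$, the equations $\partial g_s/\partial w = 0$ have a unique formal solution $w = w_s(v)$ with $w_s(0) = 0$, and its coefficients are continuous in $s$. The series $g_s$ is right equivalent to $r_s(v) + \sum w_i^2$, where $r_s(v) = g_s(v, w_s(v))$.

The $r_s$ form a $\mu$-constant family, and $r_{s_0}$ has multiplicity at least $3$. By Theorem~\ref{thm;FBP} so does $r_s$, which is therefore the residual part of $g_s$. In particular the corank is locally constant, and so it is always $3$.

We can now divide $[0, 1]$ into finitely many intervals, on each of which the residual parts form a $\mu$-constant family in three variables. At a division point the two residual parts are right equivalent, so their tangent cones differ by an element of the connected group $\mathrm{PGL}_3(\bC)$. Being superisolated is invariant under right equivalence, by Proposition~\ref{prop;mu}. Applying Proposition~\ref{prop;stable} to the intervals in turn, we join the tangent cones of $f$ and $f'$ by a path of arrangements with the same incidences. The theorem follows from Lemma~\ref{lem;root}.
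\end{proof}

\section{Symplectic: Links and Milnor Fibers}

We now join germs with different values of $t/t'$ by families of nearly holomorphic functions. In \S\ref{subsec;structures} we isolate the properties which such a family needs. The family is constructed in \S\ref{subsec;bent}, and the main theorem is proved in \S\ref{subsec;comparison}.

\subsection{Contact and Liouville Structures}\label{subsec;structures}

Equip $\bC^n$ with its Hermitian product $\langle\ ,\ \rangle$, its standard symplectic form $\omega$, and the primitive $\lambda$ given at a point $P$ by $\lambda_P = \frac12 \omega(P, \cdot\,)$. Let $B_r$ be the closed ball of radius $r$ and $S_r$ its boundary.

Let $g$ be a holomorphic germ with an isolated critical point. We call $r$ a \emph{Milnor radius} if $g$ has no other critical point in $B_r$ and $g^{-1}(0)$ is transverse to $S_{r'}$ for all $0 < r' \leq r$. The \emph{link} $g^{-1}(0) \cap S_r$ is then a contact submanifold of $(S_r, \ker \lambda)$. For small $\delta > 0$, the \emph{Milnor fibration}
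\begin{align}\label{eqn;fibration}
    g \colon B_r \cap \{|g| = \delta\} \longrightarrow \{u \in \bC : |u| = \delta\}
\end{align}
is a bundle of Liouville domains with respect to $\lambda$. Up to deformation, these objects do not depend on $r$ and $\delta$.

\begin{definition}\label{def;equiv}
Two germs are \emph{symplectically equivalent} if, for a common Milnor radius $r$,
\begin{enumerate}[(a)]
    \item a contact isotopy of $S_r$ carries one link to the other, and
    \item the Milnor fibrations are joined by a smooth family of bundles over the circle, whose fibers are Liouville domains in $(B_r, \lambda)$ with boundary on $S_r$.
\end{enumerate}
\end{definition}

By (b), the completions of the two Milnor fibers are exact symplectomorphic \cite[Proposition 11.8]{CE12}.

Given $P \in \bC^n$ and a symplectic real subspace $T \subseteq \bC^n$, let $Z(T, P) \in T$ be defined by $\omega(Z(T, P), v) = \lambda_P(v)$ for all $v \in T$. It is the Liouville vector at $P$ of any submanifold with tangent space $T$. If $T$ is complex and $P_T$ is the orthogonal projection of $P$ to $T$, then $Z(T, P) = \frac12 P_T$ and
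\begin{align}\label{eqn;complex}
    \re \langle Z(T, P), P \rangle = \tfrac12 |P_T|^2.
\end{align}
As in Donaldson's work \cite{Don96}, we use that positivity survives a small antilinear error.

\begin{lemma}\label{lem;linear}
For every $c > 0$ there is $0 < \varepsilon < 1$, independent of $n$, with the following property. Let $\alpha \colon \bC^n \to \bC$ be nonzero and complex linear, and let $\beta \colon \bC^n \to \bC$ be antilinear with $|\beta| \leq \varepsilon |\alpha|$. Then $\alpha + \beta$ is surjective and its kernel $T$ is symplectic. Moreover, $\re \langle Z(T, P), P \rangle > 0$ for every $P \neq 0$ with $|P_T| \geq c|P|$.
\end{lemma}

\begin{proof}
Let $W$ be the complex span of $P$ and the two vectors representing $\alpha$ and $\beta$. Then $T = (T \cap W) \oplus W^\perp$, and this sum is orthogonal for both the metric and $\omega$. So we may assume $n \leq 3$. Normalize $|\alpha| = |P| = 1$. For $\beta = 0$ the assertions hold, with $\re \langle Z(T, P), P \rangle \geq c^2/2$ by \eqref{eqn;complex}. The lemma follows by continuity and compactness.
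\end{proof}

\begin{lemma}\label{lem;criterion}
Let $g_\theta \colon \bC^n \to \bC$, $\theta \in [\theta_0, \theta_1]$, be a family of class $C^1$ in $(\theta, P)$ with $g_\theta(0) = 0$. Suppose that $g_{\theta_0}$ and $g_{\theta_1}$ are holomorphic with Milnor radius $r$, and that for all $\theta$:
\begin{enumerate}[(i)]
    \item at every $P \in B_r \setminus \{0\}$, the map $dg_\theta$ is surjective and its kernel $T$ is symplectic;
    \item $\re \langle Z(T, P), P \rangle > 0$ at every $P \in S_r \cap g_\theta^{-1}(0)$.
\end{enumerate}
Then $g_{\theta_0}$ and $g_{\theta_1}$ are symplectically equivalent.
\end{lemma}

\begin{proof}
By compactness, the inequality in (ii) holds on $S_r \cap \{|g_\theta| \leq \delta\}$ for some small $\delta > 0$ and all $\theta$. We only need (i) on this set and on $B_r \cap \{|g_\theta| = \delta\}$. These requirements are $C^1$-open, so we may replace $g_\theta$ by a smooth family with the same ends.

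For $|u| = \delta$, the set $g_\theta^{-1}(u) \cap B_r$ is then a compact symplectic submanifold whose Liouville field points outward along its boundary. Ehresmann's theorem gives (b). For the same reason, the sets $g_\theta^{-1}(0) \cap S_r$ form a smooth family of closed contact submanifolds of $S_r$. Gray's stability theorem and the contact isotopy extension theorem \cite[Theorems 2.2.2 and 2.6.12]{Gei08} give (a).
\end{proof}

\subsection{Bent Arrangements}\label{subsec;bent}

We return to Example~\ref{ex;arr} and put $m = 4N + 18$. Let $\varepsilon$ be given by Lemma~\ref{lem;linear} for $c = 1/(2m)$.

The multiple points of $\cA(t) \cup \cV(t)$ are rational functions of $t$, so they converge in $\bP^2$ as $t \to 0$. Each limit is $O$ or lies on a line of $\cA(0)$. Choose $0 < \rho < 1$ such that no limit lies in $\{0 < |x| \leq \rho\}$, and such that the lines of $\cA(0)$ meet the strip $\{|x| \leq \rho\}$ inside $\{|y| < 2\}$. The compact set
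\[
    K = \{|x| \leq \rho,\ |y| \leq 3\} \setminus \{|x| < \rho/2,\ |y| < 2\}
\]
then contains none of the limits. After decreasing $\tau_0$, we may assume that for $|t| \leq \tau_0$:
\begin{itemize}
    \item the lines of $\cA(t)$ meet the strip inside $\{|y| < 2\}$;
    \item if $t \neq 0$, no multiple point of $\cA(t) \cup \cV(t)$ lies in $K$.
\end{itemize}
We restrict $b$ to the polydisc $|b_1| \leq 1$, $|b_2 - 10| \leq 1$. The lines of $T_b \cA(t)$ then meet the strip inside $\{|y| > 6\}$.

Fix smooth functions $\psi, \phi \colon \bC \to [0, 1]$. We require $\psi(x) = 1$ for $|x| \leq \rho/2$ and $\psi(x) = 0$ for $|x| \geq \rho$, and likewise $\phi(y) = 1$ for $|y| \leq 2$ and $\phi(y) = 0$ for $|y| \geq 3$. For $0 < \tau \leq \tau_0$ and $\theta \in \bR/2\pi\bZ$, put $t = \tau e^{\sqrt{-1}\,\theta}$ and
\begin{align}\label{eqn;bent}
    \Lambda_\theta(x, y, z) = x - \tau^N z - (t^N - \tau^N)\, z\, \psi(x/z)\, \phi(y/z),
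\end{align}
where the last term is $0$ for $z = 0$. Let $Q_\theta$ be the product of $(x - z)(x + z)z$ with the linear forms defining the lines of $\cA(t)$ and of $T_b \cA(\tau)$. Here we use the forms written in Example~\ref{ex;arr}, composed with $T_b^{-1}$ in the second case. Set
\[
    F_\theta = \Lambda_\theta\, Q_\theta.
\]
This function is smooth on $\bC^3 \setminus \{0\}$ and satisfies $F_\theta(up) = u^m F_\theta(p)$ for $u \in \bC^\ast$. In particular Euler's identity holds: at the point $p$, both $dF_\theta$ and $\partial F_\theta$ take the value $m F_\theta(p)$ on the vector $p$. Outside the cone over $K$, the function $F_\theta$ is locally a product of $m$ linear forms.

For small $\tau$, the zero set of $\Lambda_\theta$ is the \emph{bent line}
\[
    x = \tau^N + (t^N - \tau^N)\phi(y),
\]
together with the point $O$. It agrees with $x = t^N$ where it meets $\cA(t)$, and with $x = \tau^N$ where it meets $T_b \cA(\tau)$. Let $C_\theta \subseteq \bP^2$ be the zero set of $F_\theta$. It has $m$ components, and we again call a point on two or more of them a multiple point.

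\begin{lemma}\label{lem;bent}
There are $\tau \in \bQ$, $b \in \bQ(\sqrt{-1})^2$ and a linear form $h$ over $\bQ(\sqrt{-1})$ such that, for all $\theta$:
\begin{enumerate}[(a)]
    \item the multiple points of $C_\theta$ lie outside $K \cup \{h = 0\}$, and each of them moves smoothly with $\theta$ and lies on a fixed set of components;
    \item if $[p]$ is not a multiple point, then $\partial F_\theta \neq 0$ and $|\dbar F_\theta| \leq \frac{\varepsilon}{2} |\partial F_\theta|$ at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose $\tau$. By homogeneity, it suffices to prove the inequality in (b) at points $(x, y, 1)$ with $(x, y) \in K$. There we have
\[
    \partial \Lambda_\theta = dx + O(\tau^N), \qquad |\dbar F_\theta| = |Q_\theta|\, |\dbar \Lambda_\theta| = |Q_\theta|\, O(\tau^N),
\]
with constants independent of $\tau$, $\theta$ and $b$.

If $|\Lambda_\theta| \geq \tau^{N/2}$, then $|\dbar F_\theta| \leq O(\tau^{N/2}) |F_\theta| \leq O(\tau^{N/2}) |\partial F_\theta|$ by Euler's identity. If $|\Lambda_\theta| < \tau^{N/2}$ and $\tau$ is small, then $|x| < \rho/2$, and hence $2 \leq |y| \leq 3$. The lines defined by $Q_\theta$ stay at a distance from this region which is bounded below independently of $\tau$, $\theta$ and $b$. So $dQ_\theta/Q_\theta$ is uniformly bounded there, and
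\[
    |\partial F_\theta| = |Q_\theta|\, \big|\partial \Lambda_\theta + \Lambda_\theta\, dQ_\theta/Q_\theta\big| \geq \tfrac12 |Q_\theta|.
\]
Thus the inequality in (b) holds for all $\theta$ and $b$ once $\tau$ is a small rational number.

We also have $\partial F_\theta \neq 0$ away from the multiple points. Where $F_\theta \neq 0$ this follows from Euler's identity. Where exactly one factor vanishes, it follows from the product rule.

Next we choose $b$. We require, for all $\theta$, that no line of $T_b \cA(\tau)$ pass through a multiple point of $\cA(t) \cup \cV(t)$, and that no line of $\cA(t)$ pass through a multiple point of $T_b \cA(\tau) \cup \cV(\tau)$. These lines are not vertical, so the point $O$ imposes no condition. Every other condition excludes one complex affine line in the $b$-plane, depending smoothly on $\theta$. The union of the excluded lines over $\theta \in \bR/2\pi\bZ$ is closed and of measure zero. Hence we can choose $b \in \bQ(\sqrt{-1})^2$ in the polydisc and outside this union.

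The multiple points of $C_\theta$ are now those of $\cA(t) \cup \cV(t)$, those of $T_b \cA(\tau) \cup \cV(\tau)$, and the points where a line of $\cA(t)$ meets a line of $T_b \cA(\tau)$. The first two sets share only $O$. The points of the last set lie outside the strip and on no third component. Therefore the multiple points avoid $K$, move smoothly, and lie on fixed sets of components. Finally, the linear forms which vanish at a multiple point for some $\theta$ form a closed set of measure zero. We choose $h$ outside it.
\end{proof}

With these choices, define
\begin{align}\label{eqn;family}
    f_\theta = F_\theta + h^{m+1}.
\end{align}
This is of class $C^1$ in $(\theta, p)$ on all of $\bC^3$, and $f_\theta$ and $df_\theta$ vanish at the origin. The next proposition provides a Milnor radius which is uniform in $\theta$.

\begin{proposition}\label{prop;uniform}
There is $r > 0$ such that the following hold for all $\theta$ and all $p \in \bC^3$ with $0 < |p| \leq r$.
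\begin{enumerate}[(a)]
    \item At $p$ we have $\partial f_\theta \neq 0$ and $|\dbar f_\theta| \leq \varepsilon |\partial f_\theta|$.
    \item There is $\eta \in \bC^3$ with $(df_\theta)_p(\eta) = f_\theta(p)$ and $\re \langle \eta, p \rangle > 0$. If $[p] \in K$, it can be chosen with $|\eta - p/m| \leq |p|/(2m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By compactness, it is enough to consider sequences $\theta_\nu \to \theta$ and $p_\nu \to 0$ with $[p_\nu]$ converging to some $q \in \bP^2$, and to prove (a) and (b) for large $\nu$. We write $p$, $f$ and $F$ for $p_\nu$, $f_{\theta_\nu}$ and $F_{\theta_\nu}$. All differentials are taken at $p$.

Suppose first that $q$ is not a multiple point of $C_\theta$. By Lemma~\ref{lem;bent}(b), $|\partial F|$ is bounded below by a positive multiple of $|p|^{m-1}$. Since $d(h^{m+1}) = O(|p|^m)$, assertion (a) follows, and $df$ has a right inverse of norm $O(|p|^{1-m})$. By Euler's identity,
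\[
    df(p/m) = f(p) + h(p)^{m+1}/m.
\]
We can therefore solve $df(\eta) = f(p)$ with $\eta = p/m + O(|p|^2)$. This gives (b).

Suppose next that $q$ is a multiple point of $C_\theta$, lying on $l$ components. By Lemma~\ref{lem;bent}(a), it is the limit of multiple points $[q_\nu]$ of $C_{\theta_\nu}$ on the same components. Normalize $h(q_\nu) = 1$, and put $v = p - h(p) q_\nu$. Then $h(v) = 0$ and $v = o(|p|)$.

For large $\nu$ we have $[p] \notin K$, and near $p$ the function $F$ is a product of linear forms. The $l$ forms which vanish at $q_\nu$ take the same value on $v$ and on $p$. For each remaining form, the ratio of these two values tends to $0$. Hence there are complex numbers $l_\nu \to l$ with
\[
    df(v) = l_\nu F(p), \qquad df(p) = m F(p) + (m + 1) h(p)^{m+1}.
\]
Since $h(p) \neq 0$, these two values cannot both vanish. As $f$ is holomorphic near $p$, this proves (a). For (b), take $\eta = (p + v/l_\nu)/(m + 1)$.
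\end{proof}

\subsection{Comparison}\label{subsec;comparison}

We can now combine Theorem~\ref{thm;field} with the family \eqref{eqn;family}. For a field automorphism $\sigma$ of $\bC$ and a polynomial $g$, let $\sigma(g)$ be obtained by applying $\sigma$ to the coefficients of $g$.

\begin{theorem}\label{thm;main}
For every $k \geq 2$ there are polynomials $f_1, \dots, f_k \in \overline{\bQ}[x, y, z]$, with isolated critical points at the origin, such that for all $n \geq 3$ and all $i \neq j$:
\begin{enumerate}[(a)]
    \item $f_i^{[n]}$ and $f_j^{[n]}$ are symplectically equivalent. In particular, their links are contact isotopic in $S^{2n-1}$, and their completed Milnor fibers are exact symplectomorphic.
    \item $\sigma(f_i^{[n]})$ and $f_j^{[n]}$ are not $\mu$-constant equivalent, for any field automorphism $\sigma$ of $\bC$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose distinct odd primes $N_1, \dots, N_k$, and apply \S\ref{subsec;bent} with $N = N_1 \cdots N_k$. Put
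\[
    \theta_j = 2\pi/N_j, \qquad \zeta_j = e^{\sqrt{-1}\,\theta_j}, \qquad \bK_j = \bQ(\sqrt{-1}, \zeta_j), \qquad f_j = f_{\theta_j}.
\]
At $\theta = \theta_j$ we have $t^N = \tau^N$, so the line \eqref{eqn;bent} is straight and $f_j$ is a polynomial over $\bK_j$. By Lemma~\ref{lem;bent}(a) it is superisolated. Its tangent cone is $\cC(\zeta_j \tau, \tau, b)$, and each line of this arrangement is defined over $\bK_j$.

For (a), consider $g_\theta(P) = f_\theta(p) + \sum w_i^2$, where $P = (p, w) \in \bC^3 \times \bC^{n-3}$. Let $r$ be as in Proposition~\ref{prop;uniform}. On $B_r \setminus \{0\}$ we have $\partial g_\theta \neq 0$ and $|\dbar g_\theta| \leq \varepsilon |\partial g_\theta|$. So condition (i) of Lemma~\ref{lem;criterion} holds by Lemma~\ref{lem;linear}.

Let $P \in B_r \setminus \{0\}$ be a zero of $g_\theta$, and let $T$ be the kernel of $dg_\theta$ at $P$. Put $\xi = (\eta, w/2)$, where $\eta$ is given by Proposition~\ref{prop;uniform}(b) if $p \neq 0$, and $\eta = 0$ if $p = 0$. Then $dg_\theta(\xi) = g_\theta(P) = 0$, so
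\[
    \xi \in T, \qquad \re \langle \xi, P \rangle > 0.
\]
In particular, $r$ is a Milnor radius for every $f_j^{[n]}$.

If $p = 0$ or $[p] \notin K$, then $T$ is complex and $P_T \neq 0$. Hence $\re \langle Z(T, P), P \rangle > 0$ by \eqref{eqn;complex}. If $[p] \in K$, then $|\xi| \leq |P|$ and $\re \langle \xi, P \rangle \geq |P|^2/(2m)$. So $|P_T| \geq |P|/(2m)$, and the same inequality follows from Lemma~\ref{lem;linear} and the choice of $\varepsilon$. Thus condition (ii) holds as well. Applying Lemma~\ref{lem;criterion} on the interval between $\theta_i$ and $\theta_j$, we obtain (a).

For (b), note that $\bK_i$ is Galois over $\bQ$. The lines in the tangent cone of $\sigma(f_i)$ are therefore again defined over $\bK_i$. If $\sigma(f_i^{[n]})$ and $f_j^{[n]}$ were $\mu$-constant equivalent, Theorem~\ref{thm;field} would give $\zeta_j \in \bK_i$. This is impossible, since the roots of unity in $\bK_i$ have order dividing $4N_i$.
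\end{proof}

\begin{remark}
The bound $n \geq 3$ is sharp, since for $n \leq 2$ the topology of the Milnor fibration already determines the $\mu$-constant class. The deformation of Milnor fibers constructed above is through Liouville domains. We do not claim that it is a Weinstein homotopy.
\end{remark}

Forgetting the contact structure, we get a purely topological statement about surfaces.

\begin{corollary}\label{cor;surface}
For every $k$ there are $k$ isolated surface singularities in $\bC^3$ such that any two are related by an orientation preserving homeomorphism of $(\bC^3, 0)$, and none is $\mu$-constant equivalent to another or to the complex conjugate of another.
\end{corollary}

\begin{proof}
Take $n = 3$ in Theorem~\ref{thm;main}. The links are ambient isotopic in $S_r$. By \cite[Theorem 2.10]{Mil68}, the pair $(B_r, f_j^{-1}(0) \cap B_r)$ is homeomorphic to the cone over the sphere and the link. Coning off the end of the isotopy gives the homeomorphisms. The last assertion is Theorem~\ref{thm;main}(b), with $\sigma$ the identity or complex conjugation.
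\end{proof}

\begin{remark}\label{rmk;related}
Transferring pathologies of plane curves to the $\mu$-constant stratum through superisolated singularities is the method of \cite{Lue87, Artal91, EO24}. Encoding equations in line arrangements goes back to von Staudt, and was exploited in \cite{Mne88, Vak06}. The principle that deformation inequivalent objects can become symplectically equivalent near a common degeneration appears in Catanese's study of Manetti surfaces \cite{Cat09}. Here the degeneration is $t = t' = 0$.

Kharlamov and Kulikov \cite{KK01} found cuspidal plane curves which are diffeomorphic, by complex conjugation, but not isotopic. Theorem~\ref{thm;main}(b) shows that our examples do not come from conjugation.
\end{remark}

\end{document}
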